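\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={150mm,240mm},centering]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kg}{\mathfrak g}
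\newcommand{\kh}{\mathfrak h}
\newcommand{\km}{\mathfrak m}
\newcommand{\kp}{\mathfrak p}
\newcommand{\ep}{\varepsilon}
\newcommand{\hess}{\mathrm{dd^c}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\title[Hyperbolic compactifications and big local systems]{Hyperbolicity of compactifications of manifolds admitting big local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a quasi-projective manifold with a big complex local system, which need not be semisimple. We prove that if some finite unramified cover of $U$ has a compactification of general type, then the compactifications of a further cover are Kobayashi, Picard and algebraically hyperbolic modulo a proper subvariety. The converse holds for each of the three notions. This extends and strengthens the theorem of Cadorel and Deng on nilpotent harmonic bundles. In particular, a projective manifold with a big local system is pseudo-Kobayashi hyperbolic if and only if it is of general type, as conjectured by Lang.
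\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
A quasi-projective manifold can be hyperbolic while its compactifications are not, as $\bP^1-\{0,1,\infty\}$ shows. In this example the defect disappears on a finite unramified cover. Cadorel and Deng \cite[Theorem B]{CD21} proved that the same happens whenever $U$ carries a nilpotent harmonic bundle with generically injective Higgs field: the compactifications of a suitable cover are of general type, pseudo-Picard hyperbolic and pseudo-algebraically hyperbolic. Their proof rests on a metric of negative holomorphic sectional curvature. In this paper we treat arbitrary big local systems, for which no such metric is available, and we add Kobayashi hyperbolicity to the conclusion.

A representation $\varrho:\pi_1(U)\to \mathrm{GL}_N(\bC)$ is \emph{big} if every positive dimensional subvariety through a very general point has infinite monodromy. It has \emph{infinite monodromy at infinity} if every punctured disk in $U$ centered on the boundary has infinite monodromy. We call a projective manifold $X$ \emph{fully pseudo-hyperbolic} if there is a Zariski closed subset $Z\subsetneq X$ such that
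\begin{itemize}
\item (Kobayashi) $d_X(x,y)>0$ whenever $x\notin Z$ and $y\ne x$;
\item (Picard) every holomorphic map $\Delta^*\to X$ with image not in $Z$ extends to $\Delta$;
\item (algebraic) $2g(\tilde C)-2\ge\ep\deg C$ for some $\ep>0$ and all curves $C\not\subset Z$;
\item every subvariety not contained in $Z$ is of general type.
\end{itemize}

\begin{thmx}\label{A}
Let $U$ be a quasi-compact K\"ahler manifold of log general type. Assume that there is a big representation $\varrho:\pi_1(U)\to\mathrm{GL}_N(\bC)$ with infinite monodromy at infinity. Then $U$ has a finite unramified cover all of whose smooth projective compactifications are fully pseudo-hyperbolic.
\end{thmx}

Nothing is assumed on the Zariski closure of the monodromy group. We deduce our main result, which determines exactly when such a cover exists.

\begin{thmx}\label{B}
Let $U$ be a quasi-projective manifold with a big representation $\varrho:\pi_1(U)\to\mathrm{GL}_N(\bC)$. The following are equivalent.
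\begin{enumerate}
\item Some finite unramified cover of $U$ has a smooth compactification of general type.
\item Some finite unramified cover of $U$ has a smooth projective compactification which is pseudo-Kobayashi, or pseudo-Picard, or pseudo-algebraically hyperbolic.
\item There is a finite unramified cover of $U$ all of whose smooth projective compactifications are fully pseudo-hyperbolic.
\end{enumerate}
\end{thmx}

\begin{corx}\label{C}
A projective manifold with a big complex local system is pseudo-Kobayashi hyperbolic if and only if it is of general type.
\end{corx}

The local system of a nilpotent harmonic bundle as in \cite{CD21} is big, because the Higgs field vanishes on subvarieties with finite monodromy. In that case Theorem \ref{B} adds Kobayashi hyperbolicity to \cite[Theorem B]{CD21}. Here are two examples of Theorem \ref{A} of a different nature. It applies to the complement of an ample divisor in an abelian variety, which is closed in a $\bC^*$-bundle whose fundamental group is a Heisenberg group. It also applies to the complement of $n+2$ general hyperplanes in $\bP^n$, and shows that Fermat hypersurfaces of sufficiently divisible degree are fully pseudo-hyperbolic. Our proof gives no bound for the degree of the cover.

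The proof has three parts. We first show that certain measured families of non-archimedean disks in $U$ are trivial (\S\S\ref{s:discs}--\ref{s:tight}). By duality, this produces jet differentials vanishing on an ample divisor along every system of algebraic differential equations (\S\ref{s:jets}). These differentials give the Picard and algebraic hyperbolicity directly (\S\ref{s:picard}), and the Kobayashi hyperbolicity by a gluing argument (\S\ref{s:kob}).

\subsection{Related works}
Before \cite{CD21}, hyperbolic compactifications of covers were obtained for variations of Hodge structures in \cite{Den23,BB20,Bru20}. For quotients of bounded symmetric domains, Kobayashi hyperbolicity modulo the boundary is due to Rousseau \cite{Rou16}. The closest later work is that of Cadorel, Deng and Yamanoi \cite{CDY25}. They prove that a manifold of log general type with a big \emph{reductive} representation is pseudo-Picard hyperbolic. Their theorem concerns the open manifold, and does not give algebraic or Kobayashi hyperbolicity. We use their structure theorems in \S\ref{s:ss}. Brunebarbe \cite{Bru22} studied entire curves and subvarieties of projective varieties with a large local system. Yamanoi \cite{Yam19,Yam23} proved the pseudo-Kobayashi hyperbolicity of subvarieties of log general type of semi-abelian varieties. For algebraic curves with large boundary multiplicities in covers of toric varieties, see \cite{GGW24}.

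Several ideas below are borrowed. The estimates for intersections with subvarieties of codimension two and for the ramification of spectral covers are modelled on Yamanoi's \cite{Yam04,Yam10}. In \S\ref{s:torus} we use derivations on vector extensions after Buium \cite{Bui92}, the Gauss maps of Pillay and Ziegler \cite{PZ03}, and the Wronskians of Steinmetz \cite{Ste86}. Lemma \ref{integral}(iii) follows Cherry \cite{Che94}. The passage from divisors to measures on valuations comes from globally valued fields \cite{BDHS}. Induction on differential equations is the strategy of Demailly \cite{Dem15}, and the gluing in \S\ref{s:kob} is a variant of Richberg's.

\section*{Notations}
\begin{itemize}
\item A \emph{cover} is a connected finite unramified cover. A \emph{modification} is a proper birational morphism from a manifold. \emph{Generically finite} means generically finite onto the image.
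\item $(Y,D)$ is a projective log pair with $U=Y-D$, and $\Gamma:=\varrho(\pi_1(U))$. The monodromy and the log Kodaira dimension $\bar\kappa$ of a subvariety are those of a desingularization.
\item A \emph{torus bundle} is a fiber product $L_1^\times\times_A\cdots\times_AL_r^\times$, where the $L_\nu^\times$ are line bundles on an abelian variety $A$ with the zero section removed. Semi-abelian varieties are examples.
\item $\Delta_r$ is the disk of radius $r$, $\Delta=\Delta_1$, and $\hess\log|z|=\delta_0$.
\end{itemize}
Each of the four hyperbolicity properties above is a birational invariant of $X$, and passes to projective manifolds which are generically finite and dominant over $X$. We use this without mention.

\section{Technical preliminaries}
In this section we collect what we need about the monodromy. By \cite[Theorem 6.11]{Rag72}, $\Gamma$ has a neat subgroup of finite index. A neat group is torsion free, and all its subgroups have connected Zariski closure.

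\subsection{Monodromy at infinity}
Bigness and infinite monodromy at infinity are preserved by covers and modifications.

\begin{lem}\label{infinity}
\begin{enumerate}
\item If $\Gamma$ is torsion free, then $U$ is Zariski open in a quasi-projective manifold $U^+$ to which $\varrho$ extends with infinite monodromy at infinity.
\item If $\varrho$ has infinite monodromy at infinity, then for every $m$ there is a cover of $U$ with a smooth projective compactification $\mu:X\to Y$ such that all multiplicities of $\mu^*D$ are at least $m$.
\end{enumerate}
\end{lem}
Part (i) is proved in \cite[\S3]{Bru23} and \cite[\S3]{DYK23}: one makes toroidal blow-ups and adds to $U$ the boundary components with trivial monodromy. Part (ii) is \cite[Lemma 7.2]{CD21}.

\subsection{The semisimple part}\label{s:ss}
A quasi-projective manifold is of \emph{$p$-adic type} if it has a big, unbounded and Zariski dense representation into an almost simple group over a $p$-adic field, with infinite monodromy at infinity. The next result is the dichotomy used in \cite{CDY25}.

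\begin{proposition}\label{ss}
After replacing $U$ by a modification of a cover, there are dominant morphisms $s_i:U\to S_i$, $0\le i\le q$, to quasi-projective manifolds with the following properties. The manifold $S_0$, possibly a point, carries a polarized variation of Hodge structures with generically immersive period map. The other $S_i$ are of $p$-adic type. Every subvariety contracted by all the $s_i$ has virtually solvable monodromy.
\end{proposition}
\begin{proof}
We may assume that the Zariski closure of $\Gamma$ is connected. Let $\tau:\pi_1(U)\to G(\bC)$ be the projection to one of its adjoint simple quotients. Let $\tau'$ be the generic point of a component through $\tau$ of the $\bar\bQ$-variety $\mathrm{Hom}(\pi_1(U),G)$. It is Zariski dense and $\ker\tau'\subset\ker\tau$.

Suppose that some such $\tau'$ has an adjoint trace which is not an algebraic integer. Then $\tau'$ becomes unbounded under some embedding of its field of definition in a $p$-adic field. By \cite[Corollary B]{CDY25} and Lemma \ref{infinity}(i), on a modification of a cover it is pulled back from a manifold of $p$-adic type.

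Otherwise $\tau$ is rigid and integral. All its Galois conjugates then underlie complex variations of Hodge structures \cite[Chapter 10]{Moc06}, so $\mathrm{Ad}\,\tau$ is a direct factor of a polarized integral variation, as in \cite[Theorem 5]{Sim92}. Take the sum of these integral variations, and pass to a cover where its monodromy lies in a neat arithmetic group. The image of the period map is quasi-projective \cite[Theorem 1.1]{BBT23}, and we let $S_0$ be a desingularization of it.
\end{proof}

The following is contained in \cite[Theorems E and F]{CDY25} and the construction of the spectral cover in their proofs.

\begin{thm}[Cadorel--Deng--Yamanoi]\label{spectral}
Let $S$ be of $p$-adic type. Then $S$ is of log general type. There are a finite Galois morphism $\pi:\Sigma\to S$ with $\Sigma$ normal, a generically finite morphism $a:\Sigma\to\cA$ to a semi-abelian variety, and invariant $1$-forms $\eta_j$ on $\cA$ such that
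\begin{enumerate}
\item the $a^*\eta_j$ are sections of $\pi^*\Omega_S^1$, and their elementary symmetric functions are logarithmic symmetric differentials on $S$;
\item $\pi$ is unramified outside the zero sets of those sections $a^*(\eta_i-\eta_j)$ which are not identically zero;
\item there is no non-zero semi-abelian subvariety of $\cA$ on which all the $\eta_j$ vanish.\qed
\end{enumerate}
\end{thm}

\begin{lem}\label{vhs}
Some cover of $S_0$ has a fully pseudo-hyperbolic compactification $X_0$.
\end{lem}
\begin{proof}
All but the Kobayashi property is \cite[Theorem 7.1]{CD21}. Its proof gives a normal crossing divisor $D_0\subset X_0$, a constant $c>0$ and a pseudo-K\"ahler form $\omega$ on $X_0-D_0$ such that $\hess\log|f'|_\omega\ge cf^*\omega$ along disks and $c\{\varpi\}-\{D_0\}$ is big. Here $\varpi$ is the trivial extension of $\omega$. The form $\omega$ has at most Poincar\'e growth, and the potentials of $\varpi$ have at most $\log\log$ growth \cite[Lemma 2.15]{CD21}. Choose a K\"ahler current $T\in c\{\varpi\}-(1+\ep)\{D_0\}$ which is smooth on a Zariski open set, and write $T+(1+\ep)[D_0]-c\varpi=\hess u$. The pseudo-metric $e^u|\cdot|_\omega$ is bounded on $X_0$, is smooth and positive on a Zariski open set, and satisfies $\hess\log(e^{u\circ f}|f'|_\omega)\ge f^*T$. The Ahlfors--Schwarz lemma concludes.
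\end{proof}

\subsection{The solvable part}
\begin{lem}\label{solv}
Let $W$ be a quasi-projective manifold, and let $\pi_1(W)\to\Gamma$ be a representation whose image has connected solvable Zariski closure $G$.
\begin{enumerate}
\item If $G$ is not nilpotent, then the cover of $W$ defined by some normal subgroup of finite index of $\Gamma$ dominates a projective curve of genus at least two.
\item If $G$ is nilpotent and the representation is big, then $W$ has a generically finite morphism to a torus bundle.
\end{enumerate}
\end{lem}
\begin{proof}
(i) There is a surjection $\alpha:G\to\bC\rtimes\bC^*$. It gives a character $\chi$ of $\pi_1(W)$ of infinite order and a non-zero class in $H^1(W,\bC_\chi)$. By \cite[Theorem 1]{ACM13}, a component of a jump locus $\{h^1\ge j\}$ which is not a torsion point is pulled back from the corresponding locus of an orbifold curve $C$ dominated by $W$. Taking $j=h^1(W,\bC_\chi)$, we see that $\chi$ and our class come from $C$. So $\alpha$ factors through $\pi_1^{\rm orb}(C)$.

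Define $\Gamma$ and $\alpha$ over a finitely generated ring. For each maximal ideal $\km$, the cover of $W$ given by the congruence subgroup of level $\km$ dominates the Galois cover $C_\km$ of $C$ given by $\alpha \bmod\km$. A finite group of automorphisms of a curve of genus at most one has an abelian subgroup of index at most $60$. If all $C_\km$ had genus at most one, then $\alpha(\pi_1(W))$ would be virtually abelian, which is false.

(ii) Let $(\bar W,\sum D_i)$ be a log compactification and $a:\bar W\to A$ its Albanese map. Let $\Lambda$ be the group of divisors $\sum n_iD_i$ whose class comes from $\mathrm{Pic}(A)$. A basis of $\Lambda$ gives line bundles on $A$ trivialized on $W$, that is, a morphism from $W$ to a torus bundle. It suffices to show that a smooth curve $C\to W$ contracted by this morphism has finite monodromy. As $G$ is the product of a torus and a unipotent group, it is enough to show that the image $I$ of the map $\kg_C\to\kg_W$ of rational Malcev Lie algebras is zero.

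This map is strict for the weight filtrations \cite{Hai87}. One has $\kg=\mathsf W_{-1}$, and $\kg/\mathsf W_{-2}$ is the first homology of the compactification. Since $a(C)$ is a point, $I\subset\mathsf W_{-2}$. By strictness, $I$ is spanned modulo $\mathsf W_{-3}$ by the loops around the punctures $p$ of $C$. These map to $\sum_i\mathrm{ord}_p(D_i)\gamma_i$, where $\gamma_i$ is the meridian of $D_i$.

A linear form $\phi$ on $\mathsf W_{-2}/\mathsf W_{-3}$ defines a central extension of $H_1(A,\bQ)$ by $\bQ$, of class $c\in H^2(A,\bQ)$. The map $\pi_1(W)\to H_1(A,\bQ)$ lifts to this extension, with $\gamma_i\mapsto\phi(\gamma_i)$. Hence $a^*c=\pm\sum\phi(\gamma_i)\{D_i\}$. By semisimplicity of polarizable Hodge structures, this class is the pull-back of a Hodge class of $A$. Thus $\sum\phi(\gamma_i)D_i\in\Lambda\otimes\bQ$. As $C$ is contracted, $\sum\phi(\gamma_i)\mathrm{ord}_p(D_i)=0$. So $I\subset\mathsf W_{-3}$. By strictness $I$ is the image of $\mathsf W_{-3}\kg_C\subset[\kg_C,\kg_C]$. Hence $I=[I,I]$ and $I=0$.
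\end{proof}

\section{Families of non-archimedean disks}\label{s:discs}
In this section we set up an algebraic substitute for Nevanlinna theory. Throughout, $\bF\subset\bC$ is a sufficiently large countable algebraically closed field over which the given complex varieties are defined.

Let $K$ be a countable algebraically closed field with a derivation $\partial$, whose field of constants $K^\partial$ contains $\bF$. Let $w$ be a real valuation of $K$ which is trivial on $K^\partial$. Choose a complete, algebraically closed and non-trivially valued extension $\Omega_w$ of $(K,w)$. Let $O_w$ be its valuation ring and $\bD_w$ its open unit disk. Put
\[
\tau_w(x):=\sum_{j\ge0}\frac{\partial^jx}{j!}z^j,\qquad R_w:=\{x\in K\mid \tau_w(x)\in O_w[[z]]\}.
\]
Then $\tau_w$ is a homomorphism of differential rings, and $R_w$ is a differential ring.

\begin{dfn}\label{family}
A \emph{family of disks} is a probability measure on the set of these valuations such that
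\begin{enumerate}
\item for every $x\in K^\times$, the function $w\mapsto w(x)$ is integrable and $\int w(x)=0$;
\item $K$ is algebraic over the field $L_0$ of those $x$ for which there is a finite set $G\subset K^\times$ such that, for almost every $w$, some $g\in G$ satisfies $g,gx\in R_w$.
\end{enumerate}
\end{dfn}

Fix a family of disks, and set
\[
k:=\{x\mid x\in R_w\text{ for a.e. }w\},\qquad L:=\{x\mid \tau_w(x)\text{ is meromorphic on }\bD_w\text{ for a.e. }w\}.
\]
If $x\in k-\{0\}$, then $w(x)=0$ almost everywhere by (i), so $\tau_w(x)$ is a unit of $O_w[[z]]$. Hence $k$ is a differential field. It is algebraically closed, since its algebraic closure is stable under $\partial$ and trivially valued. We have $K^\partial\subset k\subset L_0\subset L$. The field $k$ plays the role of the small functions. As $K$ is countable, we may discard null sets freely.

A \emph{place} above $w$ is an embedding of $K$ in the field of Puiseux series at a point $\zeta\in\bD_w$ which sends $x$ to the Laurent expansion of $\tau_w(x)$ whenever $\tau_w(x)$ is meromorphic. There are places at every $\zeta$. We write $v$ for the order of vanishing at a place. It is trivial on $k$ and takes integer values on $L$, and $v(\partial x)=v(x)-1$ if $v(x)\ne0$.

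A point $f\in W(L)$ of a $k$-variety $W$ is \emph{integral} if, for almost every $w$, every place above $w$ has a center on $W$. It is \emph{generic} if it lies on no proper closed $k$-subvariety.

\begin{lem}\label{integral}
\begin{enumerate}
\item Images of integral points under morphisms are integral. So are their lifts to covers, and the lifts of generic integral points to modifications.
\item Let $f$ be an integral point of a smooth $\bF$-variety, and $\omega$ a logarithmic symmetric differential over $\bF$. Then $\omega(\partial f)\in k$.
\item Let $A$ be an abelian variety over $k$, let $f\in A(L)$, and let $c(w)\in A$ be the center of $w$. Then $x(f)\in R_w$ for all $x\in\cO_{A,c(w)}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The assertions on images and modifications follow from the valuative criterion. The pull-back of a cover to $\bD_w$ is finite and unramified, hence trivial, as the residue characteristic is zero \cite[Theorem 6.3.2]{Ber93}. So the coordinates of the lift lie in $L$.

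(ii) The function $\tau_w(\omega(\partial f))$ has no pole, since $f$ is integral. Let $|\cdot|_r$ be the Gauss norm of radius $r<1$. Near its center on a log compactification, $\omega$ is a polynomial in forms $dx/x$ with regular coefficients. Every non-zero meromorphic function $h$ satisfies $|h'/h|_r\le1/r$. Hence $|\tau_w(\omega(\partial f))|_r\le r^{-\deg\omega}$, and we let $r\to1$.

(iii) Embed $A$ in $\bP^n$. Applying $\tau_w$ to the coordinates of $f$ gives an analytic map from the Berkovich disk to $\bP^n$. Let $\tilde\Omega$ be the residue field of $\Omega_w$. For $x\in k$ the reduction of $\tau_w(x)$ is constant on the disk, so the reduction of our map takes values in $A\otimes_k\tilde\Omega$. The residue field of a point of the disk is $\tilde\Omega$ or $\tilde\Omega(t)$, and $A$ has no rational curve. So every point reduces to a closed point. Preimages of closed points are open and the disk is connected. Hence the reduction is constant, which gives the assertion.
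\end{proof}

The following Schwarz lemma is our tool for excluding places.

\begin{lem}\label{schwarz}
Let $y_1,\dots,y_d\in K$. Let $s_j\in k[y]$ be polynomials of degree at most $n_j$ which are non-zero in $K$, and let $\ell_j/n_j\to\infty$. Then for almost every $w$, no place above $w$ satisfies $v(s_j)\ge\ell_j$ for all $j$.
\end{lem}
\begin{proof}
Put $e=[L_0(y):L_0]$. There is a finite set $G\subset K^\times$ such that, for almost every $w$, some $g\in G\cap R_w$ multiplies all the conjugates of the $y_i$ over $L_0$ into elements integral over $R_w$. Then $u_j:=g^{en_j}\mathrm{Norm}(s_j)$ is a product of elements integral over $R_w$, one of which is $g^{n_j}s_j$. As $\tau_w(u_j)$ is meromorphic, it lies in $O_w[[z]]$. If a place as in the statement exists at $\zeta$, then $\tau_w(u_j)$ vanishes there to order at least $\ell_j$. Therefore
\[
0<-\log|\zeta|\le \frac{w(u_j)}{\ell_j}\le\psi_j(w):=\frac1{\ell_j}\Big(w(\mathrm{Norm}(s_j))+en_j\sum_{g\in G}|w(g)|\Big).
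\]
The $\psi_j$ are non-negative almost everywhere and $\int\psi_j\to0$. By Fatou's lemma, $\liminf\psi_j=0$ almost everywhere.
\end{proof}

\section{Varieties mapping to torus bundles}\label{s:torus}
In this section we prove the following analogue of the Green--Griffiths conjecture. The torus bundle is defined over $k$, and need not descend to the constants.

\begin{thm}\label{torus}
Let $W$ be a smooth quasi-projective $k$-variety with a generically finite morphism $\alpha$ to a torus bundle $P\to A$. If $W$ has a generic integral point $f$, then $\bar\kappa(W)\le0$.
\end{thm}

We need a consequence of Picard--Vessiot theory.

\begin{lem}\label{PV}
Let $M$ be a finite dimensional differential module over $k$. Let $F$ be a differential field generated over $k$ by the coordinates of a line of $M\otimes_kF$ which is stable under the derivation. Then every $F$-point of an abelian variety over $k$ is defined over $kF^\partial$.
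\end{lem}
\begin{proof}
Let $k'$ be the Picard--Vessiot field of $M$. Its Galois group $G$ is linear, and is connected because $k$ is algebraically closed. Put $F'=\mathrm{Frac}(k'\otimes_kF)$. In a horizontal basis the line has constant coordinates. They generate over $k^\partial$ the function field $C$ of a $G$-variety $T$, and $F'$ is the function field of $T_{k'}$. A rational map from $T_{k'}$ to an abelian variety is constant on the orbits of $G_{k'}$, since $G$ is rational. So our point is defined over $k'C^G$. By Galois theory $C^G\subset F^\partial$, and $k'C^G\cap F=kC^G$ by linear disjointness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
A \emph{coset} will mean a translate of a proper abelian subvariety of $A$ by a $k$-point. Shrinking $A$, we may assume that the image of $f$ lies in no coset. Cover $A$ by finitely many affine open sets $A_i$ which contain the image of $f$ and trivialize $P$. Put
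\[
\cO_i^\sharp:=\{x\in K\mid x\in R_w\text{ for a.e. $w$ with }c(w)\in A_i\}.
\]
These are differential rings with intersection $k$. By Lemma \ref{integral}(iii), $\cO(A_i)$ maps to $\cO_i^\sharp$.

\step{Step 1. A vector extension with a derivation.}
Let $\kh\subset H^1(A,\cO)$ be the space of classes of cocycles $(c_{ij})$ such that $c_{ij}(f)=u_i-u_j$ with $u_i\in\cO_i^\sharp$. A basis of $\kh$ defines a commutative extension $p:E\to A$ by a vector group. The corresponding $u_i$ define a lift $\tilde f\in E(L)$. With $E_i=p^{-1}(A_i)$, the ring $\cO(E_i)$ maps to $\cO_i^\sharp$.

The sheaf $p_*\cO_E$ is filtered with quotients $\Sym^n\kh\otimes\cO_A$. The first page of the resulting spectral sequence is the Koszul complex $\Sym^\bullet\kh\otimes\bigwedge^\bullet H^1(A,\cO)$. Hence
\[
\cO(E)=k,\qquad H^1(E,\cO)=H^1(A,\cO)/\kh .
\]
In particular, no proper closed subgroup of $E$ surjects onto $A$. We also obtain:
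\begin{itemize}
\item[$(*)$] If $(c_{ij})$ is a cocycle of $\cO_E$ and $c_{ij}(\tilde f)=u_i-u_j$ with $u_i\in\cO_i^\sharp$, then there are $c_i\in\cO(E_i)$ with $c_{ij}=c_i-c_j$ and $c_i(\tilde f)=u_i$.
\end{itemize}
Indeed, $(c_{ij})$ is cohomologous to a cocycle of $\cO_A$, whose class lies in $\kh$ by definition. So $c_{ij}=c_i-c_j$. The element $u_i-c_i(\tilde f)$ does not depend on $i$, hence lies in $k$, and we add it to $c_i$.

Extend $\partial|_k$ to a derivation $\delta_i$ of $\cO(E_i)$. The map $x\mapsto\partial(x(\tilde f))-(\delta_ix)(\tilde f)$ is a $k$-linear derivation, that is, an element of $\mathrm{Lie}(E)\otimes\cO_i^\sharp$. Apply $(*)$ to the cocycle $\delta_j-\delta_i$. We get a derivation $\delta$ of $\cO_E$ extending $\partial|_k$ such that $(\delta x)(\tilde f)=\partial(x(\tilde f))$.

Subtracting a translation invariant vector field from $\delta$, we get a derivation $\delta_0$ which preserves the ideal $\km$ of the origin. The addition $(E,\delta_0)\times(E,\delta)\to(E,\delta)$ commutes with the derivations. Indeed, the defect is a function $E\times E\to\mathrm{Lie}(E)$, hence constant, and it vanishes on $\{0\}\times E$. It follows that $(x,y,z)\mapsto x-y+z$ commutes with $\delta$.

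\step{Step 2. The point $\tilde f$ is generic, and every irreducible $Z\subsetneq E$ with $\delta$-stable ideal lies over a coset.}
Let $Z\subset E$ be irreducible with $\delta$-stable ideal, and not lying over a coset. Put $A'=A/p(\mathrm{Stab}\,Z)$. If $A'=0$, then $\mathrm{Stab}\,Z=E$ and $Z=E$. So we must show that $A'=0$.

Let $z$ be the generic point of $Z$. The ideal of $Z-z$ in $(\cO_E/\km^n)\otimes_kk(Z)$ is stable under the derivation induced by $\delta_0$ and $\delta$. It defines a rational map from $Z$ to a Grassmannian. By noetherianity, for $n$ large, two general points with the same image differ by an element of $\mathrm{Stab}\,Z$. So $Z\to A'$ is defined over the field generated by the Pl\"ucker coordinates. By Lemma \ref{PV} it is defined over $k\cdot k(Z)^\delta$.

Take first for $Z$ the closure of $\tilde f$. Then $k(Z)^\delta\subset K^\partial\subset k$, so $Z\to A'$ is constant and $A'=0$. Thus $\tilde f$ is generic, and $k(E)^\delta\subset k$.

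For arbitrary $Z$, the set $Z-Z$ generates $E$. So the alternating sum $Z^{2n+1}\to E$ is dominant for $n$ large, and it commutes with the derivations. Let $C$ be the field of constants of $k(Z^{2n+1})$. By the above, $k(A')\subset k(E)\cap kC$. A differential field between $k$ and $kC$ is generated over $k$ by its constants \cite[Chapter II, \S1]{Kol73}. Hence $k(E)\cap kC=k$, and $A'=0$.

\step{Step 3. The valuation at the boundary of the disk.}
For $x\in R_w$ put $\hat w(x)=\inf_jw(\partial^jx)$. This equals $-\log\sup_{\bD_w}|\tau_w(x)|$. It extends to a valuation of $\mathrm{Frac}(R_w)$ with $\hat w(\partial x)\ge\hat w(x)$. We claim that $\hat w$ is trivial on $k(E)$ for almost every $w$.

If $c(w)\in A_i$, then $\{\hat w>0\}$ is a $\delta$-stable prime ideal of $\cO(E_i)$. If it is not zero, its zero set lies over a coset by Step 2. There are countably many cosets, so we fix one. Let $A'\ne0$ be the corresponding quotient of $A$, with origin at the image of the coset, and let $g\in A'(L)$ be the image of $f$. Let $\theta(w)$ be the minimum of $\hat w(x(g))$ for $x$ in the maximal ideal of $\cO_{A',0}$ if $w$ is centered at $0$, and let $\theta(w)=0$ otherwise. We must show that $\theta=0$ almost everywhere.

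Choose $g_n$ with $ng_n=g$. By Lemma \ref{integral}(i), $g_n\in A'(L)$. Fix a symmetric very ample line bundle on $A'$, and let $h=-\int\min_iw(x_i)$ be the height of a point with homogeneous coordinates $x_i$. By the product formula, $h(g)=n^2h(g_n)$. Choose independent sections $\sigma_0,\sigma_1$ such that $\sigma_0$ vanishes at no $n$-torsion point. Put $x=(\sigma_1/\sigma_0)(g_n)$, and $a_e=(\sigma_1/\sigma_0)(e)\in k$ for $e\in A'[n]$. Let $\lambda(w)$ be the valuation of $\sigma_0(g_n)$ in a local frame at the center of $w$, so that $\int\lambda=h(g_n)$.

Let $M_j$ be the $K^\partial$-span of the monomials of degree at most $j$ in the $a_e$. Choose $j$ such that $q':=\dim M_{j+1}\le2q$, where $q:=\dim M_j$. Let $\mathcal W$ be the Wronskian of a basis of $M_{j+1}$ together with a basis of $xM_j$. It is non-zero, because $x\notin k$. We have
\begin{equation}\label{wronskian}
q\,\theta(w)\le w(\mathcal W)+(q+q')\lambda(w).
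\end{equation}
Indeed, in a local frame $\sigma_0^{q+q'}\mathcal W$ is a Wronskian of elements of $R_w$, by Lemma \ref{integral}(iii). So the right side is non-negative. If $\theta(w)>0$, the center of $w$ for $g_n$ is a point $e\in A'[n]$, and $\hat w(x-a_e)\ge\theta(w)$ since multiplication by $n$ is unramified. Replacing $x$ by $x-a_e$ does not change $\mathcal W$, and \eqref{wronskian} follows. Thus $\theta$ is bounded by a non-negative function of integral at most $3h(g)/n^2$. Fatou's lemma proves the claim.

\step{Step 4. The torus coordinates.}
Let $t^{(i)}_\nu\in L$ be the torus coordinates of $f$ over $A_i$. If $c(w)\in A_i$, then all places above $w$ are centered in $P|_{A_i}$. So $\tau_w(t_\nu^{(i)})$ has no zero or pole, and is a constant times a unit of $O_w[[z]]$. Hence $\hat w(t_\nu^{(i)})=w(t_\nu^{(i)})$ and $\partial t_\nu^{(i)}/t_\nu^{(i)}\in\cO_i^\sharp$. By $(*)$ these logarithmic derivatives lie in $\cO(E_i)$. We now drop the index $i$.

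Suppose that some of the $t_\nu$ are algebraically dependent over $k(E)$. Differentiating a shortest relation shows that a non-trivial monomial $y$ in them lies in $k(E)$. As $\delta y/y$ is regular on $E_i$, the components of the divisor of $y$ are $\delta$-stable. By Step 2 they do not dominate $A$. The fibers of $p$ are affine spaces, so $y\in k(A)$. We may therefore discard some factors of $P$, keeping $\alpha$ generically finite, and assume that the $t_\nu$ are algebraically independent over $k(E)$. Then $\alpha$ is dominant, $\delta$ extends to $\tilde P:=E\times_AP$, and $f$ gives a generic integral point of $\tilde P$.

Let $b=\sum b_It^I$ with $b_I\in k(E)^\times$. The terms are linearly independent over $K^\partial$, and their logarithmic derivatives lie in $k(E)$. Their Wronskian is non-zero, so each term is a $k(E)$-linear combination of derivatives of $b$. By Step 3,
\begin{equation}\label{monomial}
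\hat w(b)=\min_I w(t^I)\quad\text{for a.e. }w.
\end{equation}

\step{Step 5. Almost no disk meets the ramification divisor of $\alpha$.}
First let $Z$ be a closed subset of codimension at least two in an affine open set $\mathrm{Spec}\,k[y]$ of $\tilde P$, and put $d=\dim\tilde P$. Fix an integer $M$. The polynomials $s$ of degree at most $n$ in $y$ span a space of dimension at least $cn^d$. The degree of $\delta^js$ is $O(n+j)$. Impose successively the conditions $\delta^js|_Z=0$ for $j<Mn$. Each of them is $k$-linear once the previous ones hold, and has codimension $O_M(n^{d-2})$. So there is a solution $s\ne0$ for $n$ large. At a place centered in $Z$ we have $v(s)\ge Mn$. By Lemma \ref{schwarz}, there is no such place for almost every $w$.

Now let a place be centered on a component $T$ of the ramification divisor of $\alpha$. By the above, we may assume that $\alpha(T)$ is dense in a divisor of $P$. Its preimage in $\tilde P$ is a prime divisor, with local equation $b$ near the center. Then $v(b)\ge2$, so $0<v(\delta b)<v(b)$. Hence $b$ does not divide $\delta b$, and the center lies in $\{b=\delta b=0\}$. This set has codimension two, so the place is again excluded.

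\step{Step 6. Conclusion.}
Let $\mathrm{vol}$ be the product of an invariant volume form of $A$ with $\bigwedge dt_\nu/t_\nu$. Let $\omega$ be a logarithmic $m$-canonical form on $W$, and put $x=\omega/\alpha^*\mathrm{vol}^m$. This function is regular outside the ramification divisor. By Step 5, $\tau_w(x)$ has no pole.

The form $\mathrm{vol}$ has a simple pole along every divisorial valuation of $k(P)$ which is trivial on $k(A)$ and monomial in $t$. The same is true for $\alpha^*\mathrm{vol}$ along the extensions of these valuations to $k(W)$, so $x$ is regular along them. Hence the coefficients $c_j$ of the minimal polynomial of $x$ over $k(P)$ have non-negative value at the monomial valuations with rational weights, and by continuity at those with real weights. By \eqref{monomial}, $\hat w(c_j)\ge0$. It follows that $\lim_{r\to1}|\tau_w(x)|_r\le1$, that is, $x\in R_w$ for almost every $w$. So $x\in k$, and all logarithmic plurigenera of $W$ are at most one.
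\end{proof}

\section{Integral points and big representations}\label{s:tight}
In this section we pass from torus bundles to arbitrary monodromy. Let $U\dashrightarrow S$ be a dominant rational map. We say that $U$ is \emph{tight over $S$} if the following holds for all sufficiently large $\bF$ and all families of disks: every integral point $f$ of $U$ which is generic over $\bF$ and maps $\bF(S)$ into $k$ lies in $U(k)$.

\begin{thm}\label{tight}
\begin{enumerate}
\item A manifold $S$ of $p$-adic type is tight over a point.
\item Let $U$ be as in Proposition \ref{ss}. If $U$ is of log general type, $\varrho$ is big and $\Gamma$ is neat, then $U$ is tight over $S_0$.
\end{enumerate}
\end{thm}
\begin{proof}
In a variety of log general type, the subvarieties through a very general point are of log general type. We take $\bF$ so large that the points generic over $\bF$ are very general in this sense, and in the sense of the definition of bigness. We embed $K$ in $\bC$ over $\bF$.

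(i) Use the notation of Theorem \ref{spectral}, and lift $f$ to $f'\in\Sigma(K)$. By Lemma \ref{integral}(ii), the elements $a^*\eta_j(\partial f')$ are algebraic over $k$, hence lie in $k$. By purity, the ramification locus of $\pi$ is a union of prime divisors. Let $\Theta$ be one of them. Some non-zero section $a^*\eta$ of $\pi^*\Omega^1_S$, with $\eta=\eta_i-\eta_j$, vanishes on $\Theta$. We claim that for almost every $w$ no place is centered in $\Theta$.

At such a place write $a^*\eta=\sum g_l\,dx_l$, with coordinates $x_l$ on $S$. Then $v(g_l)>0$ and $v(\partial x_l)\ge0$. As $a^*\eta(\partial f')\in k$, this forces $a^*\eta(\partial f')=0$, which we now assume.

Divide $\cA$ by the largest semi-abelian subvariety on which $\eta$ vanishes. Let $T$ be the closure of the image of $\Sigma$ in the quotient, and $d=\dim T$. Since $\eta$ vanishes on $a(\Theta)$, the image of $\Theta$ is a point $o$. Let $\Phi$ be the formal primitive of $\eta$ vanishing at $o$. It is non-zero on each formal branch of $T$, because $a^*\eta\ne0$. So $\hat\cO_{T,o}/((\Phi)+\km_o^\ell)$ has dimension $O(\ell^{d-1})$. Hence for each $M$ and all large $n$, there is a non-zero function $s\in(\Phi)+\km_o^{Mn}$ which is a polynomial of degree at most $n$ in fixed affine coordinates of $T$ near $o$. At a place centered in $\Theta$, the Puiseux series $\Phi(f')$ has zero derivative and positive order, so it is zero. Thus $v(s)\ge Mn/\deg\pi$, and Lemma \ref{schwarz} proves the claim.

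So $f$ is integral on the complement of the branch locus, and $f'$ is integral by Lemma \ref{integral}(i). Let $W$ be a desingularization of the closure of $f'$ in $\Sigma_k$. It is of log general type, because $\Sigma$ is, and it is generically finite over $\cA$. By Theorem \ref{torus} it is a point.

(ii) Let $W$ be a desingularization of the closure of $f$ in $U_k$, and suppose that $\dim W>0$. Then $W$ is of log general type and $\varrho$ is big on $W$. By (i) and the assumption on $\bF(S_0)$, all the $s_i$ contract $W$. So Lemma \ref{solv} applies, and the morphisms which it provides descend to $k$ by specialization. Either $W$ is generically finite over a torus bundle, or a cover of $W$ dominates a curve of genus at least two. In the first case $W$ contradicts Theorem \ref{torus}. In the second case the curve does, as it embeds in its Jacobian.
\end{proof}

\section{Construction of jet differentials}\label{s:jets}
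In this section we turn tightness into an existence theorem. Let $s:V\to S$ be a surjective morphism of normal projective varieties, with $V$ birational to $U$. Let $H$ be a very ample line bundle on $V$, and let $B$ be the pull-back of a very ample line bundle on $S$. Fix a finite affine covering $(V_\alpha)$ of $V$ trivializing both.

For a cover $U'$ of $U$, let $V'$ be the normalization of $V$ in $U'$, and $V'_\alpha$ the preimage of $V_\alpha$. Let $\cJ$ be the sheaf of jet differentials, that is, the differential $\bF$-algebra freely generated by $\cO_{V'}$. It is graded by the weight.

\begin{dfn}
Let $F$ be a differential field whose constants contain $\bF$, and let $f\in V'(F)$ lie in all the $V'_\alpha$. A \emph{witness of size $N$} for $f$ is a family $Q_\alpha\in\cJ(V'_\alpha)\otimes_\bF F^\partial$ of weight at most $N$ such that the elements $Q_\alpha(f)\in F$ are non-zero and satisfy the transition relations of $H^{-1}\otimes B^N$.
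\end{dfn}

The $Q_\alpha$ need not be homogeneous, and they need only glue along $f$.

\begin{thm}\label{jets}
Assume that $\varrho$ has infinite monodromy at infinity and that $U$ is tight over $S$. Then there are a cover $U'$, an integer $N$ and a non-zero section $\sigma$ of a power of $H$ on $V$ such that, for all $F$, every $f\in V'(F)$ with $\sigma(f)\ne0$ has a witness of size $N$.
\end{thm}
\begin{proof}
Choose an affine open set $V_0\subset\bigcap V_\alpha$ which is also open in $U$, and put $\cR=\cJ(V_0)$. Let $\kp$ be a differential prime of $\cR$ with $\kp\cap\cO(V_0)=0$. Let $K$ be an algebraic closure of $\mathrm{Frac}(\cR/\kp)$, and $f\in U(K)$ the tautological point. Lift $f$ compatibly to all Galois covers of $U$.

\begin{claim}\label{onewitness}
One of these lifts has a witness.
\end{claim}
\begin{proof}[Proof of Claim \ref{onewitness}]
The values of the jet differentials on all the lifts form a quasi-coherent $\cO_V$-algebra $\cJ_f\subset K$. Exhaust it by coherent submodules $M_1\subset M_2\subset\cdots$ containing $1$. Consider the real valuations $w$ of $K$ which are trivial on $K^\partial$. Let $\mathcal D$ be the smallest $\bQ$-vector space of functions of $w$ which contains the functions $w(x)$, $x\in K^\times$, and is stable under $\max$.

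Represent $H$ and $B$ by effective divisors, and let $h(w)$ and $b(w)$ be the valuations of their local equations at the center of $w$ on $V$. Let $-\xi_n(w)$ be the minimum of $w$ on the stalk of $M_n$ at this center. The functions $h,b,\xi_n$ are non-negative. They lie in $\mathcal D$, as one sees from global generators of twists by $H$. Let $\mathcal L\subset\mathcal D$ be spanned by $b$, the $\xi_n$ and the $w(x)$.

Every $x\in K$ is a root of a polynomial with coefficients in some $H^0(V,M_n\otimes H^n)$. If $u$ is the leading coefficient, then $\max(0,-w(x))\le w(u)+nh+\xi_n$. So each $\phi\in\mathcal D$ is at most $ch+l$ for some $c\in\bQ$ and $l\in\mathcal L$. Let $p(\phi)$ be the infimum of these $c$.

We show that $h\le l$ for some $l\in\mathcal L$. Otherwise $p$ is finite and sublinear, and $p(h)=1$. The Hahn--Banach theorem gives a linear form $\deg\le p$ with $\deg h=1$. It is positive and vanishes on $\mathcal L$. Enumerate $K^\times=\{x_n\}$, and choose $c_n>0$ with $\sum c_n\deg|w(x_n)|\le1$. The set $\mathcal K$ of valuations with $c_n|w(x_n)|\le1$ for all $n$ is compact for pointwise convergence, and contains the trivial valuation.

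We have $\deg\phi\le\sup_{\mathcal K}\phi$. Indeed, suppose that $\deg\phi>t>\sup_{\mathcal K}\phi$. For each $j$ the function $\phi-t\sum_{n\le j}c_n|w(x_n)|$ has positive degree, so it is positive at some $w_j$. Rescale $w_j$ so that $\phi(w_j)=t$. A subsequence converges to a point of $\mathcal K$ where $\phi=t$, which is absurd. By the Hahn--Banach and Riesz theorems, $\deg$ is therefore given by a probability measure on $\mathcal K$.

For this measure the $\xi_n$ vanish almost everywhere. So the stalk of $\cJ_f$ at the center of $w$ lies in $R_w$. We thus have a family of disks, and $L_0$ contains the function fields of all covers of $U$. If a place were centered in $D$, Lemma \ref{infinity}(ii) would give $v(D)\ge m$ for all $m$. So $f$ is integral. Since $b=0$ almost everywhere, the product formula shows that almost every $w$ is trivial on $\bF(S)$. Its center then lies over the generic point of $S$, whence $\bF(S)\subset k$. By tightness $f\in U(k)$. So $h=0$ almost everywhere, contradicting $\deg h=1$.

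Hence there are $x\in K^\times$ and integers $c,n>0$ with $w(x)\ge h-cb-c\xi_n$ for all $w$. Let $F\subset K$ be the differential field generated by a lift of $f$, chosen so that $M_n\subset F$. Note that $K^\partial$ is algebraic over $F^\partial$. Let $y\in F$ be the norm of $x$, and $e=[F(x):F]$. Regard $y$ as a rational section of $(H^{-1}\otimes B^c)^e$. By the valuative criterion, its expression $y_\alpha$ on $V_\alpha$ is integral over the finitely generated algebra $T_\alpha:=F^\partial[M_n(V_\alpha)]$. Enlarging $n$ and $F$, we may assume that $y\in\mathrm{Frac}(T_\alpha)$.

The normalization of $T_\alpha$ is finite over it. So for some $n_0$ there is a non-zero global section $(d_\alpha)$ of $F^\partial[M_n]\otimes H^{n_0}$ with each $d_\alpha$ in the conductor. Then $d_\alpha y_\alpha^j\in T_\alpha$ for all $j$. Taking $j>n_0$ and multiplying by suitable sections of powers of $H$ and $B$, we obtain a witness.
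\end{proof}

Let $V'$ be the model on which this witness lives. Let $\cR'$ be its jet algebra over $V_0$, and $\kp'$ the prime of the lift. After inverting one element $u\notin\kp'$ in $\cR'/\kp'$, the constants occurring in the witness are defined and the $Q_\alpha(f)$ are invertible. The same formulas then give a witness for every point whose prime contains $\kp'$ but not $u$. As $\cR'$ is finite, unramified and Galois over $\cR$, we may take $u\in\cR-\kp$. By conjugation we get witnesses of bounded size for all points of $V'$ whose prime in $\cR$ contains $\kp$ but not $u$.

By the Ritt--Raudenbush theorem \cite[Chapter III]{Kol73}, the radical differential ideals of $\cR$ satisfy the ascending chain condition, and each is a finite intersection of differential primes. Suppose that the theorem fails, and take an ideal of this kind which is maximal among those for whose zeros it fails. Witnesses persist on larger covers, so this ideal is a prime $\kp$, and clearly $\kp\cap\cO(V_0)=0$. But the theorem holds where $u\ne0$ by the above, and where $u=0$ by maximality. This is a contradiction.
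\end{proof}

\section{Picard and algebraic hyperbolicity}\label{s:picard}
In this section we prove Theorem \ref{A} except for the Kobayashi property. A K\"ahler compactification of a manifold of log general type is Moishezon, hence projective. So we may assume that $U$ is as in Theorem \ref{tight}(ii). Apply Theorem \ref{jets} to a compactification $V\to S$ of $s_0$. Let $X$ be a smooth projective compactification of a cover of $U$ which maps to $V'$ and to the manifold $X_0$ of Lemma \ref{vhs}. We may assume that $X_0$ maps to $S$. Let $Z\subsetneq X$ be the union of $\{\sigma=0\}$, of the locus where $X\to V$ is not finite, and of the preimage of the exceptional set of $X_0$.

\begin{proposition}\label{three}
The manifold $X$ is Picard and algebraically hyperbolic modulo $Z$, and every subvariety not contained in $Z$ is of general type.
\end{proposition}
\begin{proof}
Let $f:\{|z|>1\}\to X$ be holomorphic with image not in $Z$. It is a point with values in the field of meromorphic functions. Its witness is a non-zero holomorphic section of $f^*(H^{-1}\otimes B^N)$. The norm of this section is bounded by a polynomial in the quantities $|(x\circ f)^{(j)}/(x\circ f)|$, for finitely many rational functions $x$. Jensen's formula and the lemma on the logarithmic derivative give
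\[
T_{f,H}(r)\le N\,T_{f,B}(r)+O(\log^+T_{f,H}(r)+\log r)
\]
outside a set of finite measure. The image of $f$ in $X_0$ extends across $\infty$, so $T_{f,B}(r)=O(\log r)$. Hence $T_{f,H}(r)=O(\log r)$. By \cite[Lemma 4.3]{CD21} the image of $f$ in $V$ extends, and therefore so does $f$.

Let $\tilde C$ be the normalization of a curve $C\not\subset Z$, of genus $g$, and put $\chi=\max(0,2g-2)$. Endow $\bC(C)$ with the derivation dual to a holomorphic $1$-form if $g\ge1$, and with $d/dz$ if $g=0$. This vector field has $\chi$ poles, counted with multiplicity. So the witness is a non-zero rational section of $H^{-1}\otimes B^N$ on $\tilde C$ with at most $2N\chi$ poles. Thus $H\cdot C\le N\,B\cdot C+2N\chi$. By the algebraic hyperbolicity of $X_0$ and the Hurwitz formula, $B\cdot C$ is at most a fixed multiple of $\chi$. The class $H$ is big with augmented base locus in $Z$, so $H\cdot C\ge\ep\deg C$. This gives the algebraic hyperbolicity.

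Finally let $W$ be a desingularization of a positive dimensional subvariety not contained in $Z$. Take for $F$ the fraction field of its complex jet algebra, whose constants are $\bC$. The witness is a non-zero section of $\cJ_W\otimes H^{-1}\otimes B^N$. The sheaf $\cJ_W$ is filtered by tensor products of symmetric powers of $\Omega^1_W$. So $H\otimes B^{-N}$ embeds in a tensor power of $\Omega_W^1$. The image of $W$ in $X_0$ is a point or is of general type, so $B^N$ embeds in such a power too. Hence so does the big line bundle $H$. By the theorem of Campana and P\u aun \cite[Theorem 7.11]{CP19}, $W$ is of general type.
\end{proof}

\section{Criterion for Kobayashi hyperbolicity}\label{s:kob}
A disk may satisfy a differential equation only approximately, and the witness of that equation then glues only approximately along it. In this section we control the error on models where disks do not bubble.

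\begin{dfn}
A function $x\in\bC(U)$ is a \emph{Schottky function} if there are a smooth projective compactification $X$ of a cover of $U$ and a Zariski closed set $Z\subsetneq X$ with the following property. If $f_n:\Delta\to X$ are holomorphic and $f_n(0)$ converges to a point outside $Z$, then for $n$ large the $x\circ f_n$ are uniformly bounded on a fixed disk around $0$.
\end{dfn}

By the Cauchy estimates, the Schottky functions form a field $\cS(U)$, which is algebraically closed in $\bC(U)$. They pull back under dominant morphisms. Moreover $\cS(U)=\bC(U)$ if and only if some $X$ as above is pseudo-Kobayashi hyperbolic. Indeed, if a transcendence basis consists of Schottky functions, the Kobayashi--Royden metric is locally bounded below on a Zariski open set. The converse is the distance decreasing property.

Keep the notation of \S\ref{s:jets}, and assume that $U\to S$ is a morphism. Let $\omega$ be the Fubini--Study form of $H$. Below, $\sigma$ denotes a section of a power $H^{d_0}$ such that $\|\sigma\|\le1$ and $\{\sigma\ne0\}$ is a non-empty open subset of $U$.

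\begin{dfn}\label{bubblefree}
The model $V$ is \emph{bubble-free over $S$} if there is a dense Zariski open set $S^\circ\subset S$ with the following property. For every $\sigma$, every compact $\cN\subset S^\circ$ and every $M$ there is $C$ such that
\[
\sup_{\Delta_{1/2}}|g'|_\omega\le C\,\|\sigma(g(0))\|^{-1/M}
\]
for all $g:\Delta\to U$ lying over $\cN$ such that $\int g^*\omega\le M$ and $\sigma\circ g$ has at most $M$ zeros.
\end{dfn}

\begin{thm}\label{criterion}
Assume that $\varrho$ has infinite monodromy at infinity, that $U$ is tight over $S$, that $V$ is bubble-free over $S$, and that $\bC(S)\subset\cS(U)$. Then $\cS(U)=\bC(U)$.
\end{thm}
\begin{proof}
Take $V'$ and $\sigma$ from Theorem \ref{jets}, with $\{\sigma\ne0\}$ contained in $U$ and in all the $V_\alpha$. Let $\cR$ be the complex jet algebra of $V'$ over $\{\sigma\ne0\}$. Shrink $S^\circ$ so that $B$ is trivial over it, and give $B$ the flat metric there.

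Let $X\to V'$ be a smooth compactification of a further cover, which we shall take deep enough. A \emph{disk} is a holomorphic map $f:\Delta\to X$ which lies over a compact set $\cN\subset S^\circ$ and satisfies $\sigma(f(0))\ne0$. The constants $C$ may depend on $X$ and $\cN$, but not on $f$. The \emph{punctures} of $f$ are the points mapped to the boundary of the cover. By Lemma \ref{infinity}(ii), we can arrange that $\sigma\circ f$ vanishes at each puncture to an order as large as we please. Let $\nu$ be the sum of $f^*\omega$ and of the part of the divisor of $\sigma\circ f$ supported at the punctures. Put
\[
\Theta_f(r):=\int\log^+\frac r{|z|}\,d\nu,\qquad\lambda_f:=-\log\|\sigma(f(0))\|.
\]

\step{Step 1. A weak bound for jets.}
Let $\ep>0$ and $0<r<1$, and put $h=1+\Theta_f(r)+\lambda_f$. The disk of radius $re^{-\ep h/2}$ has $\nu$-mass at most $2/\ep$. So it contains no puncture if $X$ is deep enough in terms of $\ep$. By Jensen's formula it contains at most $2d_0/\ep$ zeros of $\sigma\circ f$. Definition \ref{bubblefree} gives
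\begin{equation}\label{weak}
|f'|_\omega\le Ce^{\ep h}\quad\text{on the disk of radius }e^{-\ep h}/C.
\end{equation}
Let $Q\in\cJ(V'_\alpha)$ and $x\in\cR$. By the Cauchy estimates, for every $\ep>0$ and $X$ deep enough,
\begin{equation}\label{jetbound}
|Q(f)(0)|\le Ce^{\ep(\lambda_f+\Theta_f(r))},\qquad|x(f)(0)|\le Ce^{c\lambda_f+\ep\Theta_f(r)}.
\end{equation}
In the first inequality $f(0)$ lies over a fixed compact subset of $V_\alpha$. In the second, $c$ depends only on $x$.

\step{Step 2. A differential ideal.}
Let $\ka$ be the set of $x\in\cR$ for which there are $c,t,r>0$ and $X$ such that, for every $\cN$ and all disks,
\[
|x(f)(0)|\le Ce^{c\lambda_f-t\Theta_f(r)}.
\]
By \eqref{jetbound} this is a radical ideal. We check that it is stable under $\partial$. Use \eqref{weak} with $r/4$ in place of $r$, and put $\rho=e^{-2\ep h}/C$ with $C$ large. For $|z|\le e^{-\lambda_f}\rho$ consider the disk $f_z(\zeta)=f(z+\zeta/2)$. We have $\lambda_{f_z}\le\lambda_f+1$. The contribution of $\Delta_\rho$ to $\Theta_f(r/4)$ is bounded, and $|\zeta-z|\le2|\zeta|$ outside $\Delta_\rho$. So $\Theta_{f_z}(r)\ge\Theta_f(r/4)-C$. The Cauchy estimate on the disk of radius $e^{-\lambda_f}\rho$ now gives $\partial x\in\ka$, if $2\ep<t$.

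It suffices to prove that $1\in\ka$. Indeed, this says that $\Theta_f(r)\le C(1+\lambda_f)$. Let $f_n(0)$ converge to a general point of $X$. Since $\bC(S)\subset\cS(U)$, the $f_n$ lie over a compact subset of $S^\circ$ after restriction to a fixed smaller disk. Then \eqref{weak} bounds their derivatives on a fixed disk, so all rational functions are Schottky functions.

\step{Step 3. Gluing.}
Suppose that $1\notin\ka$. Let $\kp$ be one of the finitely many minimal primes of $\ka$; it is a differential ideal. There is an element outside $\kp$ which multiplies $\kp$ into $\ka$. Take a witness for the tautological point over $\mathrm{Frac}(\cR/\kp)$, clear the denominators of its constants, and multiply by this element. We obtain $a=(a_1,\dots,a_q)\in\cR^q$ and $Q_{\alpha i}\in\cJ(V'_\alpha)$ such that $Q_\alpha:=\sum_ia_iQ_{\alpha i}$ satisfies
\[
Q_\alpha\notin\kp,\qquad Q_\alpha-g_{\alpha\beta}Q_\beta\in\ka,\qquad a_i\partial a_j-a_j\partial a_i\in\ka.
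\]
Here $g_{\alpha\beta}$ is the cocycle of $H^{-1}\otimes B^N$. We shall prove that $Q_\alpha\in\ka$, a contradiction.

Choose open sets $O'_\alpha\Subset O_\alpha\Subset V_\alpha$ such that the $O'_\alpha$ cover $V$. Choose smooth functions $0\le\chi_\alpha\le\chi$, equal to $0$ on $O'_\alpha$ and to a constant $\chi>0$ near $\partial O_\alpha$, with $\hess\chi_\alpha\le\omega/4$.

Fix a small $r_0$. For a disk $f$, let $\varphi\le0$ be the Green potential of $\nu$ on $\Delta_{r_0}$, and put $\ell(z)=1-\log(r_0^2-|z|^2)$. This function is subharmonic. We write $\lesssim$ for an inequality up to a factor $e^{C\ell}$. We omit $f$ from the notation, and regard the $Q_\alpha$ and $Q_{\alpha i}$ as local sections of $H^{-1}\otimes B^N$. Put $\|a\|=\|\sigma\|^d|a|$, with $d$ large. Apply \eqref{jetbound} to the largest disk in $\Delta_{r_0}$ centered at a given point, and the definition of $\ka$ to the disk of radius $1/2$ centered there. For some $t\in(0,1)$ and every $\ep>0$, we get over $\bar O_\alpha$ and $\bar O_\alpha\cap\bar O_\beta$
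\begin{gather}
\|Q_{\alpha i}\|\lesssim(e^\varphi\|\sigma\|)^{-\ep},\qquad\|a\|\lesssim\|\sigma\|e^{-\ep\varphi},\label{g1}\\
\|\sigma\|^d\|Q_\alpha-Q_\beta\|\lesssim e^{t\varphi},\qquad\|\sigma\|^{2d}|a\wedge a'|\lesssim e^{t\varphi}.\label{g2}
\end{gather}
Take $\kappa=1/(4dd_0)$, $t'=\kappa t/20$ and $\ep=t'/2$. This fixes $X$. Define
\[
u_\alpha:=\log\frac{\|Q_\alpha\|}{|a|}+\kappa\log\|a\|-\chi_\alpha,\qquad\psi:=t'\varphi+C_1\ell,\qquad
\Psi:=\max\Big(\psi,\max_{f(z)\in O_\alpha}u_\alpha\Big).
\]
By \eqref{g1},
\begin{equation}\label{g3}
e^{u_\alpha}\lesssim e^{-2\ep\varphi}\|a\|^{\kappa-\ep}\qquad\text{and}\qquad e^{u_\alpha}\lesssim e^{-2\ep\varphi}\|\sigma\|^{\kappa/2}.
\end{equation}
Consider the region where $u_\alpha>\psi-1$, away from the punctures. There \eqref{g3} gives $\|a\|\ge e^{C_2\ell+t\varphi/4}$, where $C_2\to\infty$ with $C_1$. For $C_1$ large, \eqref{g2} has two consequences in this region.

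First, $|a\wedge a'|\le|a|^2$. So $\hess\log|a|$ is bounded, and by the choice of $\kappa$
\[
\hess u_\alpha\ge\tfrac12f^*\omega-C\,\hess|z|^2.
\]
Second, $e^{u_\alpha+\chi_\alpha}$ and $e^{u_\beta+\chi_\beta}$ differ by a quantity $\lesssim e^{t\varphi}\|a\|^{\kappa-1}\lesssim e^{3t\varphi/4}$, which is an arbitrarily small multiple of $e^\psi$. So $u_\beta>u_\alpha$ if $f(z)$ lies in $O'_\beta$ and near $\partial O_\alpha$.

It follows that $\Psi-t'\varphi+C|z|^2$ is subharmonic outside the punctures. Near a puncture $\varphi-\log\|\sigma\|$ is bounded, so this function is bounded above by \eqref{g3}. Hence on all of $\Delta_{r_0}$
\begin{equation}\label{curv}
\hess\Psi\ge t'\nu-C\,\hess|z|^2.
\end{equation}

\step{Step 4. An Ahlfors--Schwarz argument.}
We claim that $\Psi\le C\ell$. For each fixed $f$ the $u_\alpha$ are bounded above, as $d$ is large. So for $C_3>C_1$ the function $\Psi-C_3\ell$ attains its maximum at some $z_0$. We may assume that $\Psi(z_0)=u_\alpha(z_0)$. On the disk of center $z_0$ and radius $(r_0-|z_0|)/2$ we have $\Psi\le\Psi(z_0)+C$. By \eqref{curv} and Jensen's formula, the quantity $\Theta(1/2)$ of this disk, rescaled to $\Delta$, is bounded. Then \eqref{jetbound} gives $u_\alpha(z_0)\le C+C_4\ell(z_0)$, the factor $\|\sigma\|^{-\ep}$ being absorbed as in \eqref{g3}. The constant $C_4$ comes from the rescaling, and depends only on the weights of the $a_i$ and $Q_{\alpha i}$. Choosing $C_3>C_4$ proves the claim.

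Jensen's formula and \eqref{curv} now give $\Psi(0)\le C-t'\Theta_f(r_0/2)$. Choose $\alpha$ with $f(0)$ over $O'_\alpha$. At $z=0$, by \eqref{jetbound},
\[
\|\sigma\|^d\|Q_\alpha\|=e^{u_\alpha}\|a\|^{1-\kappa}\le Ce^{-(t'-\ep)\Theta_f(r_0/2)}.
\]
As $Q_\alpha-g_{\alpha\beta}Q_\beta\in\ka$, this shows that all the $Q_\beta$ lie in $\ka$.
\end{proof}

It remains to construct bubble-free models.

\begin{proposition}\label{models}
\begin{enumerate}
\item If $U$ is of $p$-adic type, it has a bubble-free model over a point.
\item If the geometric generic fiber of $U\to S$ is irreducible and has a generically finite morphism to a torus bundle, then $U$ has a bubble-free model over $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
We compactify torus bundles by adding $0$ and $\infty$ to each factor. In case (i), Theorem \ref{spectral} gives a generically finite morphism $U\to\Sym^e\bar\cA$, with $e=\deg\pi$. In case (ii), the torus bundle and the morphism spread out to a family $P$ over a cover, of some degree $e$, of an affine open set $S^\circ$. We get a generically finite morphism from $U|_{S^\circ}$ to $S\times\Sym^e\bar P$, where $\bar P$ is a projective completion of the fiberwise compactification. In both cases let $V$ be the normalization in $\bC(U)$ of the closure of the image.

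Suppose that disks $g_n$ violate Definition \ref{bubblefree} with $C=n$. Let $z_n$ maximize $(3/4-|z|)|g_n'(z)|_\omega$, and put $\delta_n=1/|g_n'(z_n)|_\omega$. Then $\delta_n\to0$ and $\|\sigma(g_n(0))\|\ge\delta_n^M$. Moreover $|g_n'|_\omega\le2/\delta_n$ on the disks of radius $\delta_n$ around $0$ and $z_n$.

(ii) By Brody's argument, a subsequence of $g_n(z_n+\delta_n\zeta)$ converges on $\bC$ to a non-constant map of finite area. The $g_n$ lift to $e$ disks in $P$. These converge to rational curves in fibers of $\bar P$, one of which is not constant. Its projection to the abelian variety is constant. By Hurwitz's theorem, each of its non-constant torus coordinates omits $0$ and $\infty$ on $\bC$. This is impossible for a rational function.

(i) Lift $g_n$ on $\Delta_{7/8}$ to homogeneous coordinates $F_n$ such that $\log|F_n|$ is the Green potential of $g_n^*\omega$. The bounds on the area and on the derivative give $|F_n(0)|,|F_n(z_n)|\ge\delta_n^C$. By Harnack's inequality, $\sigma(F_n)$ is a Blaschke product of degree at most $M$ times a function whose modulus lies in $[\delta_n^C,1]$ on $\Delta_{5/6}$.

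Fix a non-principal ultrafilter. Let $\Omega$ be Robinson's field of complex sequences which are $O(\delta_n^{-C})$ for some $C$, modulo those which are $O(\delta_n^C)$ for all $C$. It is complete and algebraically closed for a non-archimedean absolute value which is trivial on $\bC$ and satisfies $|(\delta_n)|<1$. The Taylor series of the $F_n$ at $z_n$ define an analytic map $G$ from the open unit disk $\bD$ over $\Omega$ to $V$. By the above, $\sigma(G)\ne0$ and $|G'(0)|>1$.

Evaluate on $g_n$ one of the symmetric differentials of Theorem \ref{spectral}(i). The result is holomorphic, and is a differential polynomial in $F_n$ divided by a power of $\sigma(F_n)$. By the maximum principle it is $O(\delta_n^{-C})$ on a disk of fixed radius around $z_n$. So the value of this differential on $G$ has no pole. As in Lemma \ref{integral}(ii), it is bounded by $1$ on $\bD$.

Since $|G'(0)|>1$, the argument of Lemma \ref{integral}(iii) shows that $G$ has non-constant reduction at the Gauss point of some disk of radius $|b|<1$. Lift $G$ to $\Sigma$ over a finite extension of the valued field at this point. As $V$ is finite over $\Sym^e\bar\cA$, some lift has non-constant reduction in $\bar\cA$. After translation by an $\Omega$-point of the torus, it reduces to a non-constant curve in $\cA$. The derivation $b\,d/dz$ preserves the valuation ring and induces a non-zero derivation on this curve. Each $\eta_j$ takes on it a value of modulus at most $|b|$. So all the $\eta_j$ vanish on the curve, and on the semi-abelian subvariety which it generates. This contradicts Theorem \ref{spectral}(iii).
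\end{proof}

\section{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{A}]
Keep the assumptions of \S\ref{s:picard}. By Proposition \ref{three}, it remains to show that $\cS(U)=\bC(U)$. Lemma \ref{vhs} gives $\bC(S_0)\subset\cS(U)$. For $i\ge1$ we get $\bC(S_i)\subset\cS(U)$ by applying Theorem \ref{criterion} to $S_i$ over a point, which is possible by Theorem \ref{tight}(i) and Proposition \ref{models}(i).

Let $S$ be a normal projective variety with function field $\cS(U)$. After a modification, $U\to S$ is a morphism, and its geometric generic fiber is irreducible. Suppose that it has positive dimension. A very general fiber is contracted by all the $s_i$, and $\varrho$ is big on it. So Lemma \ref{solv} applies to this fiber.

If the monodromy of the fiber is nilpotent, then $U$ has a bubble-free model over $S$ by Proposition \ref{models}(ii). It is tight over $S$, since it is tight over $S_0$. Theorem \ref{criterion} gives $\cS(U)=\bC(U)$, a contradiction.

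Otherwise Lemma \ref{solv}(i) gives a compactified Galois cover $X$ of $U$, a cover $S'$ of a Zariski open subset of $S$, and a dominant rational map over $S'$ from a component of $X\times_SS'$ to a smooth projective family $\mathcal C\to S'$ of curves of genus at least two. Let $x$ be a rational function on $\mathcal C$ which is not constant on the fibers. Let $f_n:\Delta\to X$ be such that $f_n(0)$ converges to a general point. We may take $X$ so deep that, on a fixed disk, the $f_n$ lie over a small ball of $S$. Over such a ball $\mathcal C$ is Kobayashi hyperbolic. So all branches of $x$ along the $f_n$ and their Galois conjugates are bounded on a fixed disk. The minimal polynomial of $x$ over $\bC(U)$ therefore has coefficients in $\cS(U)=\bC(S)$. This is again a contradiction.
\end{proof}

The converse in Theorem \ref{B} rests on the following lemma.

\begin{lem}\label{converse}
If $\varrho$ is big and $U$ is not of log general type, then the images of the non-constant rational maps from semi-abelian varieties are Zariski dense in $U$.
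\end{lem}
\begin{proof}
We may assume that $\Gamma$ is neat. Let $d>0$ be minimal such that the $d$-dimensional subvarieties which are not of log general type do not lie in a countable union of proper subvarieties. Let $W$ be a desingularization of one of them through a very general point. By minimality and the Iitaka fibration, $\bar\kappa(W)\le0$.

After a cover and a modification, $W$ dominates a positive dimensional variety $T$ with $\bar\kappa(T)\ge0$. Indeed, if the monodromy of $W$ is not solvable, we can take $T$ of log general type \cite[Corollary B]{CDY25}. If it is solvable, we take the closure of the quasi-Albanese image.

If the general fiber of $W\to T$ had positive dimension, it would be of log general type by minimality. The log Kodaira dimension is subadditive for such fibrations \cite{KP17}, so we would get $\bar\kappa(W)>0$. Thus $W\to T$ is generically finite. This excludes the first case and gives $\bar\kappa(W)=0$. By Kawamata's theorem \cite[Theorem 28]{Kaw81}, $W$ is birational to a semi-abelian variety.
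\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Clearly (iii) implies (i) and (ii). Assume (i) or (ii). Replacing $U$ by a cover, we may assume that $\Gamma$ is neat and that $Y$ itself has the given property. Let $U^+$ be as in Lemma \ref{infinity}(i). The extension of $\varrho$ to $U^+$ is big. In case (i), $U^+$ is of log general type. In case (ii) the same follows from Lemma \ref{converse}, because each of the three hyperbolicity properties confines rational curves and images of abelian varieties to a proper subvariety. We apply Theorem \ref{A} to $U^+$ and restrict the cover to $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Covers preserve the Kodaira dimension and the Kobayashi--Royden metric. So the corollary is the case of Theorem \ref{B} where $U$ is projective.
\end{proof}

\end{document}
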